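\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,esint}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\dv}{div}

\title[Global strong solutions for cross-diffusion systems]{Global strong solutions for cross-diffusion systems with an arbitrary number of species}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Shigesada--Kawasaki--Teramoto population model, with positive coefficients in detailed balance, and the Stefan--Maxwell system. The number of species, the space dimension and the size of the data are arbitrary. We prove that every weak solution is strong for positive times: its time derivative and its second space derivatives belong to $L^p$, up to the boundary, for some $p>1$. The solutions are not assumed to be bounded, continuous or strictly positive. We also show that they are H\"older continuous outside a closed set of parabolic codimension larger than two.
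\end{abstract}

\maketitle

\section{Introduction}\label{s1}

This article deals with the regularity of solutions of diffusion systems in which the flux of each species depends on the gradients of all the others. Our main example comes from ecology. It is the model of Shigesada, Kawasaki and Teramoto \cite{SKT79} (SKT), where individuals move faster in crowded places. A second example is the diffusion of a gas mixture according to the Stefan--Maxwell law.

For large data and many species, the existence theory for these models rests on an entropy inequality. It gives a square integrable gradient, while the time derivative and the second derivatives are obtained only as distributions. The diffusion matrix is in general neither symmetric nor positive definite, and no upper bound on the population densities is known. To the best of our knowledge, it has remained open whether there are global \emph{strong} solutions, that is, solutions all of whose derivatives in the equation are functions in some space $L^p$.

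We prove here that every weak solution is strong in this sense, for an exponent $p>1$ which depends only on the coefficients and the domain. The exponent is close to $1$. We do not obtain continuity everywhere or uniqueness, and the existence of global \emph{classical} solutions is not decided by our results.

Two difficulties have to be overcome.
\begin{itemize}
\item[-] The linear $L^p$ theory requires some continuity of the coefficients. Here they depend on a solution which may be discontinuous.
\item[-] In the population model the diffusion matrix grows with the densities, so that the natural time scale varies from point to point without bound.
\end{itemize}
For the first, we bound the difference quotients in time, point by point, by the square of a maximal function of the gradient. This bound is useful once the gradient is integrable to a power larger than two. We obtain that property from a stopping time argument on cylinders whose shape follows the local density, which takes care of the second difficulty.

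The plan is the following. The equations and the theorems are presented in Section \ref{s2}. Section \ref{s3} is algebraic: we check our hypotheses for the two models and construct an entropy which remains regular when some species are absent. The higher integrability of the gradient is proved in Section \ref{s4}, the second order estimates in Section \ref{s5}, and the bound on the singular set in Section \ref{s6}.

As regards earlier work, local classical solutions are due to Amann \cite{Ama89}; see \cite{Bot11} for gas mixtures. Global weak solutions were constructed in \cite{CJ04}, \cite{CDJ18} for the population model, and in \cite{JS13}, \cite{MT15}, under various boundary conditions, for mixtures. Global smooth solutions with large data have recently been obtained for the SKT system with two species \cite{SKT26} (see \cite{BDD25} for the triangular case). Bothe obtained them for the Stefan--Maxwell system with three species \cite{Bot26b} or with special friction laws \cite{Bot26a}, \cite{Bot26c}. Where they apply, these results say much more than ours, but they do not cover general systems with more species. For such systems the closest work is that of Braukhoff, Raithel and Zamponi \cite{BRZ22}, who prove interior partial regularity for the Stefan--Maxwell system and for \emph{bounded} solutions of the SKT system. Partial regularity does not control the second derivatives near the singular set, or exclude that they have a part carried by it. Theorem \ref{t2.1} settles both points, and Theorem \ref{t2.2} removes the boundedness assumption.

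\section{The Models and the Main Results}\label{s2}

\subsection{Setting of the problem}
Let $\Omega\subset\R^d$, $d\ge1$, be a smooth bounded domain with outer normal $\nu$. The unknown $u=(u_1,\dots,u_N)$ satisfies
\begin{equation}\label{e2.1}
\partial_tu=\dv(A(u)\nabla u)+f(u)\ \text{ in }\Omega\times(0,T),\qquad A(u)\partial_\nu u=0\ \text{ on }\partial\Omega .
\end{equation}
It takes its values in a set $\D$ which is either the orthant $[0,\infty)^N$ or the simplex $\{u_i\ge0,\ \sum u_i=1\}$. The tangent space $\E$ is $\R^N$ in the first case and $\{\sum\xi_i=0\}$ in the second.

The \emph{SKT system} is set on the orthant:
\begin{equation}\label{e2.2}
\partial_tu_i=\Delta P_i(u)+u_i\Big(b_{i0}-\sum_{j=1}^Nb_{ij}u_j\Big),\qquad P_i(u)=u_i\Big(a_{i0}+\sum_{j=1}^Na_{ij}u_j\Big).
\end{equation}
Thus $A=DP$. We take $a_{i0},a_{ij}>0$ and $b_{i0},b_{ij}\ge0$. We assume one of the two conditions of \cite{CDJ18}, detailed balance or weak asymmetry:
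\begin{equation}\label{e2.3}
\begin{aligned}
&\pi_ia_{ij}=\pi_ja_{ji}\ \text{ for all }i,j\text{ and some }\pi_1,\dots,\pi_N>0,\\
\text{or}\quad&4a_{ii}>\textstyle\sum_{j=1}^N(\sqrt{a_{ij}}-\sqrt{a_{ji}})^2\ \text{ for all }i.
\end{aligned}
\end{equation}
In the second case we set $\pi_i=1$.

The \emph{Stefan--Maxwell system} is set on the simplex. The $u_i$ are mass fractions, the $M_i>0$ are molar masses, and the mole fractions are $X_i=u_i/(M_iu_M)$, where $u_M=\sum u_j/M_j$. The matrix $A$ is defined by $(A(u)\nabla u)_i=-u_iV_i$ and
\begin{equation}\label{e2.4}
\nabla X_i=\sum_{j\ne i}d_{ij}X_iX_j(V_j-V_i),\qquad\sum_iu_iV_i=0,
\end{equation}
with constants $d_{ij}=d_{ji}>0$. The reaction term $f:\D\to\E$ is any Lipschitz function.

Only a few properties of these models will be used. We write
\[
\rho(u)=1+\sum_iu_i,\qquad|\xi|_u^2=\sum_i\frac{\xi_i^2}{u_i}.
\]
We assume first that
\begin{equation}\label{e2.5}
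\begin{gathered}
A:\D\to\mathcal L(\E)\text{ is of class }C^1\text{ with bounded derivative},\\
f:\D\to\E\text{ satisfies }|f(a)-f(b)|\le C(\rho(a)+\rho(b))|a-b|.
\end{gathered}
\end{equation}
In particular $|A|\le C\rho$ and $|f|\le C\rho^2$. We assume next that there is a $C^2$ function $g$, defined on the part of $\D$ where all $u_i>0$, such that for $\xi\in\E$
\begin{equation}\label{e2.6}
0\le D^2g(u)(\xi,\xi)\le C|\xi|_u^2,\qquad D^2g(u)(\xi,A(u)\xi)\ge c\,\rho(u)|\xi|_u^2 .
\end{equation}
Both models satisfy \eqref{e2.5} and \eqref{e2.6}, as shown in Section \ref{s3}.

\subsection{Regularity and existence results}
A \emph{weak solution} is a $\D$-valued function
$u\in L^2(0,T;H^1(\Omega))\cap L^\infty(0,T;L^1(\Omega))$ such that
\begin{equation}\label{e2.7}
\iint\big(-u\cdot\partial_t\phi+A(u)\nabla u:\nabla\phi-f(u)\cdot\phi\big)=0\qquad\forall\phi\in C_c^\infty(\overline\Omega\times(0,T))^N.
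\end{equation}
By the Gagliardo--Nirenberg inequality, $u\in L^{2+2/d}(\Omega\times(0,T))$. No entropy inequality is required.

\begin{thm}\label{t2.1}
Assume \eqref{e2.5} and \eqref{e2.6}. There is $p\in(1,3/2)$, depending only on $\Omega$, $A$ and $f$, such that every weak solution of \eqref{e2.1} satisfies, for every compact interval $I\subset(0,T)$,
\begin{gather}
|u|+|\nabla u|\in L^{2p}(\Omega\times I),\label{e2.8}\\
u\in W^{1,p}(I;L^p(\Omega))\cap L^p(I;W^{2,p}(\Omega)).\label{e2.9}
\end{gather}
The equation holds almost everywhere, and $\partial_\nu u=0$ in the sense of traces.
\end{thm}

\begin{thm}\label{t2.2}
Under the same assumptions, every weak solution is locally H\"older continuous on $(\overline\Omega\times(0,T))\setminus\Sigma$. Here $\Sigma$ is relatively closed, and its parabolic Hausdorff measure of dimension $d+2-2p<d$ is zero.
\end{thm}

Under \eqref{e2.3}, Theorem 1 of \cite{CDJ18} provides a weak solution of \eqref{e2.2} for every $T>0$ and all nonnegative data of finite entropy. Hence:

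\begin{cor}\label{c2.3}
Let $N$, $d$ and $T$ be arbitrary and assume \eqref{e2.3}. For all $u_i^0\ge0$ with $u_i^0\log u_i^0\in L^1(\Omega)$, the SKT system with no-flux conditions and initial value $u^0$ has a strong solution on $(0,T)$, with the properties stated in Theorems \ref{t2.1} and \ref{t2.2}.
\end{cor}

\begin{rem}\rm
The implication from \eqref{e2.8} to \eqref{e2.9} is proved for every $p\in(1,\infty)$. It uses no entropy, only \eqref{e2.5} and the spectral bound \eqref{e3.1} below. For bounded solutions the converse follows from the Gagliardo--Nirenberg inequality, so the two properties are then equivalent.
\end{rem}

Unless stated otherwise, the positive constants $c,C$ depend on $\Omega$, $A$, $f$ and on parameters already fixed, but not on $u$.

\section{The Diffusion Matrices and their Entropies}\label{s3}

\subsection{The population model}
Property \eqref{e2.5} is clear. For $g=\sum\pi_iu_i\log u_i$ the first part of \eqref{e2.6} holds, and
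\[
D^2g(\xi,A\xi)=\sum_i\pi_i\Big(a_{i0}+\sum_ja_{ij}u_j\Big)\frac{\xi_i^2}{u_i}+\sum_{i,j}\pi_ia_{ij}\xi_i\xi_j\ \ge\ c\rho|\xi|_u^2-C|\xi|^2 .
\]
As in \cite{CDJ18}, the terms with $j=i$ give $2\pi_ia_{ii}\xi_i^2$, and those belonging to a pair $\{i,j\}$, $i\ne j$, give at least
$-\frac12(\sqrt{\pi_ia_{ij}}-\sqrt{\pi_ja_{ji}})^2(\xi_i^2+\xi_j^2)$.
By \eqref{e2.3}, the form is therefore also at least $c|\xi|^2$. A convex combination of the two lower bounds yields \eqref{e2.6}.

\subsection{The Stefan--Maxwell fluxes}
The fluxes $u_iV_i$ solve a linear system whose matrix is polynomial in $u$ and invertible on the closed simplex; see \cite[Theorem 3.1]{MT15} and \cite{Gio99}. The entries of $A$ are thus rational functions without poles on $\D$, and \eqref{e2.5} holds.

For \eqref{e2.6} we use the Gibbs energy $g=\sum(u_i/M_i)\log X_i$; compare \cite[Section 3.4]{MT15}. Given $\xi\in\E$, let $\dot X=DX(u)\xi$, and let $V$ solve \eqref{e2.4} with $\dot X$ in place of $\nabla X$. Since $\partial_ig=M_i^{-1}\log X_i$, we have $D^2g(\xi,\eta)=u_M\sum\dot X_i\eta_i/u_i$. It follows that
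\[
D^2g(\xi,\xi)=u_M\sum_i\frac{\dot X_i^2}{X_i},\qquad
D^2g(\xi,A\xi)=u_M\sum_{i<j}d_{ij}X_iX_j(V_i-V_j)^2 .
\]
By \eqref{e2.4} and the Cauchy--Schwarz inequality, the second expression is at least $c$ times the first. Moreover, $\sum\dot X_i^2/X_i$ and $|\xi|_u^2$ are the variances of $i\mapsto\xi_i/u_i$ under the probability vectors $X$ and $u$. They are comparable because $c\le X_i/u_i\le C$. This proves \eqref{e2.6}.

\subsection{The modified entropy}
The Hessian of $g$ is singular where a species vanishes. In \cite{BRZ22} this is remedied, on bounded sets, by a ``glued'' entropy. We need a version which scales correctly for large $u$. We obtain it by shifting the argument of $g$, as is done in \cite[Section 4.2]{MT15}, but by a fixed fraction of $\rho$.

\begin{lem}\label{l3.1}
Assume \eqref{e2.5} and \eqref{e2.6}. Then for all $u\in\D$,
\begin{equation}\label{e3.1}
\operatorname{Re}\mu\ge c\rho(u)\quad\text{for every eigenvalue $\mu$ of }A(u).
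\end{equation}
Moreover there is $h\in C^2(\D)$ such that
\begin{equation}\label{e3.2}
|D^2h(u)|\le\frac C{\rho(u)},\qquad D^2h(u)(\xi,A(u)\xi)\ge c|\xi|^2\qquad(u\in\D,\ \xi\in\E).
\end{equation}
\end{lem}

\begin{proof}
Apply \eqref{e2.6} to the real and imaginary parts of an eigenvector and add the results. This gives \eqref{e3.1} when all $u_i>0$, and then on $\D$ by continuity.

For small $\varepsilon>0$, the affine map $\ell(u)=(1-2N\varepsilon)u+\varepsilon\rho(u)(1,\dots,1)$ sends $\D$ into itself; recall that $\rho=2$ on the simplex. We have $\ell_i\ge\varepsilon\rho$ and $|\ell-u|\le C\varepsilon\rho$, and the linear part of $\ell$ is $\ell'=\mathrm{Id}+O(\varepsilon)$. Put $h=g\circ\ell$ and $\eta=\ell'\xi$. Then $|\xi|^2\le C\rho|\eta|_\ell^2$ and
\[
\ell'A(u)\xi=A(\ell)\eta+e,\qquad|e|\le C\varepsilon\rho|\xi|,\qquad|e|_\ell\le C\sqrt\varepsilon\,\rho|\eta|_\ell .
\]
Hence $D^2h(\xi,A\xi)\ge(c-C\sqrt\varepsilon)\rho|\eta|_\ell^2$, while $|D^2h|\le C/(\varepsilon\rho)$. We fix $\varepsilon$ small enough.
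\end{proof}

\section{The Gradient Estimate}\label{s4}

In this section we prove \eqref{e2.8}. From now on $u$ is a weak solution, $\rho$ stands for $\rho(u(x,t))$, and
\[
G=|\nabla u|+\rho .
\]
We use two classical tools. The first is the Neumann heat kernel $k$ of $\Omega$. For $t$ in a bounded part of a sector $|\arg t|\le\vartheta<\pi/2$, it satisfies
\begin{equation}\label{e4.1}
|\partial_t^j\nabla_x^l\nabla_y^mk(t,x,y)|\le C|t|^{-(d+2j+l+m)/2}\exp(-c|x-y|^2/|t|).
\end{equation}
See \cite{EI70} for real $t$ and \cite[Theorem 3.4.8]{Dav89} for the extension of the bound on $k$ to complex $t$. The bounds on the derivatives extend by the semigroup property and Cauchy's formula.

The second is the maximal operator $\M$ on $\R^{d+1}$, taken over all products of a ball and an interval which contain the given point. Functions are extended by zero. Being dominated by a composition of two Hardy--Littlewood operators, $\M$ is bounded on $L^s$ for $s>1$. Consequently, for a function in $L^s$, almost every point is a Lebesgue point with respect to such products \cite{JMZ35}.

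\subsection{The entropy equation}
The flux $A(u)\nabla u$ is not known to be square integrable, so nonlinear test functions need a justification. (For the Stefan--Maxwell system, the entropy equality is proved in \cite{BGT25}.) Let $T_\delta=e^{\delta^2\Delta}$ be the Neumann heat semigroup. Note that $T_\delta u$ has values in $\D$.

\begin{lem}\label{l4.1}
Let $\Psi\in C^1(\D;\E)$ with $|\Psi|+\rho|D\Psi|\le C$, and let $\zeta\in C_c^\infty(\overline\Omega\times(0,T))$. Then $\phi_\delta=T_\delta(\zeta\Psi(T_\delta u))$ is uniformly bounded. As $\delta\to0$, it tends to $\zeta\Psi(u)$ in $L^2$, and $\rho\nabla\phi_\delta$ tends to $\rho\nabla(\zeta\Psi(u))$ weakly in $L^2$.
\end{lem}

\begin{proof}
The first two assertions are clear. We have $\rho(a)|\Psi(a)-\Psi(b)|\le C|a-b|$. Indeed, this is the mean value theorem if $\rho(b)\ge\rho(a)/2$, and otherwise $|a-b|\ge c\rho(a)$. Since $T_\delta1=1$, we may subtract the constant $\zeta(y)\Psi(u(y))$ when we compute $\nabla\phi_\delta(y)$. Thus, by \eqref{e4.1},
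\[
\rho(y)|\nabla\phi_\delta(y)|\le C\rho(y)+\frac C{\delta^{d+1}}\int_\Omega e^{-c|x-y|^2/\delta^2}\big(|T_\delta u(x)-u(x)|+|u(x)-u(y)|\big)\,dx .
\]
We use $\|T_\delta u-u\|_{L^2}\le\delta\|\nabla u\|_{L^2}$ and an $H^1$ extension of $u$ to $\R^d$. They show that $\rho\nabla\phi_\delta$ is bounded in $L^2$. In particular $\nabla\phi_\delta\rightharpoonup\nabla(\zeta\Psi(u))$, and this identifies the weak limit of $\rho\nabla\phi_\delta$ on each set where $\rho$ is bounded.
\end{proof}

Let $H\in C^2(\D)$ with $|D^2H|\le C/\rho$. We claim that
\begin{equation}\label{e4.2}
\iint\zeta\,D^2H(u)(\nabla u,A\nabla u)=\iint\big(H\partial_t\zeta-DH\cdot(A\nabla u\,\nabla\zeta)+\zeta\,DH\cdot f\big).
\end{equation}
By \eqref{e2.7}, $T_\delta u$ belongs to $W^{1,1}(0,T;C(\overline\Omega))$. If $H$ has compact support, we take $\Psi=DH$ and obtain
\[
-\iint H(T_\delta u)\partial_t\zeta=\iint(f\cdot\phi_\delta-A\nabla u:\nabla\phi_\delta).
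\]
As $\rho^{-1}A\nabla u\in L^2$, Lemma \ref{l4.1} gives \eqref{e4.2} in the limit. For general $H$ we have $|DH|+|H|/\rho\le C(1+\log\rho)$. If $\chi$ is a cut-off function equal to $1$ near $0$, the functions $H\chi(n^{-1}\log\rho)$ satisfy the same bounds as $H$, uniformly in $n$. Since $\rho\in L^{2+2/d}$, we may let $n\to\infty$ by dominated convergence.

\subsection{Estimates on cylinders}
There is $r_\Omega\le1$ such that, for $x\in\overline\Omega$ and $r\le r_\Omega$, the set $\Omega_r(x)=\Omega\cap B_r(x)$ is star-shaped with respect to a ball of radius $cr$. The Poincar\'e and Gagliardo--Nirenberg inequalities hold on these sets with the usual scaling. A \emph{cylinder} is a set $Q=\Omega_r(x)\times J$, where $J\subset(0,T)$ is an interval. We put
\[
\theta=r^2/|J|,\qquad u_Q=\fint_Qu,\qquad\rho_Q=\fint_Q\rho=\rho(u_Q).
\]
The cylinder $aQ$ has the same center as $Q$, radius $ar$ and duration $a|J|$.

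\begin{lem}\label{l4.2}
Let $\bar u\in\D$, $\bar\rho=\rho(\bar u)$ and $L=1+\log_+(\rho/\bar\rho)$. Then
\begin{equation}\label{e4.3}
\fint_{\frac12Q}G^2\le C\fint_Q\Big[\Big(1+\frac\theta{\rho+\bar\rho}\Big)\frac{|u-\bar u|^2}{r^2}L^2+\rho^2\Big].
\end{equation}
\end{lem}

\begin{proof}
Let $H(u)=h(u)-h(\bar u)-Dh(\bar u)\cdot(u-\bar u)$. The function $\rho$ is affine, and
\[
\int_0^1\frac{ds}{(1-s)\bar\rho+s\rho}\le\frac L\rho,\qquad\int_0^1\frac{(1-s)\,ds}{(1-s)\bar\rho+s\rho}\le\frac1{\bar\rho}.
\]
Hence $\rho|DH|\le C|u-\bar u|L$ and $|H|\le C|u-\bar u|^2L/(\rho+\bar\rho)$. We use \eqref{e4.2} with the square of a cut-off function for $\frac12Q$ in $Q$. The result follows from \eqref{e3.2}, Young's inequality and $r\le1$.
\end{proof}

A \emph{weighted mean} on $Q$ is a function $m(t)=\int_\Omega u(\cdot,t)\eta$, where $\eta\ge0$ is smooth and supported in $B_r(x)$, $\int_\Omega\eta=1$ and $\eta+r|\nabla\eta|\le Cr^{-d}$. The next lemma does not use the entropy.

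\begin{lem}\label{l4.3}
Let $\lambda>0$ and $K\ge1$, and suppose that
\begin{equation}\label{e4.4}
\fint_QG^2\le K\lambda^2,\qquad\lambda r\le K\theta .
\end{equation}
Then, for $q\ge2$,
\begin{equation}\label{e4.5}
\Big(\fint_Q|u-u_Q|^q\Big)^{1/q}\le Cr\Big(\fint_QG^q\Big)^{1/q}+C\lambda r\Big(1+\frac{\rho_Q}\theta\Big).
\end{equation}
Suppose also that $\rho_Q\le K\theta$. Then every weighted mean satisfies $|m-u_Q|\le C\lambda r$ on $J$, and $w=(u-u_Q)/(\lambda r)$ satisfies
\begin{equation}\label{e4.6}
\fint_{\frac12Q}|w|^2\Big(\frac{|u-u_Q|}\theta\Big)^{2/d}\le C .
\end{equation}
In addition, if $|v|\le C$ on a measurable set $Q'\subset\frac12Q$, then for all $\kappa\in(0,1/4)$,
\begin{equation}\label{e4.7}
\int_{Q'}|w-v|^2\le C\kappa^2|Q|+C_\kappa\int_{Q'}|w-v| .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{e2.7},
\begin{equation}\label{e4.8}
|m'|\le Cr^{-d}\int_{\Omega\cap\operatorname{supp}\eta}\Big((\rho(m)+|u-m|)\frac{|\nabla u|}r+\rho^2\Big).
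\end{equation}
With $\gamma(t)^2=\fint_{\Omega_r}G^2$, Poincar\'e's inequality gives $|m'|\le C(\rho(m)\gamma/r+\gamma^2)$. By \eqref{e4.4},
\[
\int_J\frac\gamma r\le C\frac{\lambda r}\theta\le C,\qquad\int_J\gamma^2\le C\lambda r .
\]
At some time $\rho(m)\le C\rho_Q$, so Gronwall's lemma gives $\rho(m)\le C(\rho_Q+\lambda r)$ on $J$. The oscillation of $m$ is then at most $C\lambda r(1+\rho_Q/\theta)$. Poincar\'e's inequality in $x$ now yields \eqref{e4.5}, and also the bound on $m-u_Q$.

We choose $\eta\ge cr^{-d}$ on $B_{r/2}(x)$. Since $u$ is nonnegative, we find $\fint_{\Omega_{r/2}}|u-u_Q|\le C\theta$ for almost every time. The Gagliardo--Nirenberg inequality gives \eqref{e4.6}.

Finally, cover $\Omega_{r/2}(x)$ by sets $\Omega_{\kappa r}(x_j)$ with bounded overlap, and let $m_j$ be weighted means on them. They are weighted means on $Q$ with constants depending on $\kappa$, so $|m_j-u_Q|\le C_\kappa\lambda r$. Poincar\'e's inequality on the small sets shows that $w=w'+w''$ on $\frac12Q$, with $\int|w'|^2\le C\kappa^2|Q|$ and $|w''|\le C_\kappa$. Then $|w-v|^2\le|w-v|(|w'|+C_\kappa)$, and \eqref{e4.7} follows.
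\end{proof}

\begin{lem}\label{l4.4}
For all $K\ge1$ and $\varepsilon>0$ there is $\delta\in(0,1)$ with the following property. Suppose that \eqref{e4.4} holds and that
\[
\rho_Q\le K\theta,\qquad\theta\le K(\rho_Q+\lambda r),\qquad\fint_QG\le\delta\lambda,\qquad\fint_Q\rho^2\le\delta\lambda^2 .
\]
Then $\fint_{\frac14Q}G^2\le\varepsilon\lambda^2$.
\end{lem}

\begin{proof}
Here $o(1)$ denotes a bound which tends to $0$ with $\delta$, uniformly in $u$, $Q$ and $\lambda$. Let $m$ be a weighted mean with weight supported in $B_{r/2}(x)$. The $L^1$ Poincar\'e inequality gives $\fint_Q|u-m|\le C\delta\lambda r$. By \eqref{e4.7} with $v=(m-u_Q)/(\lambda r)$,
\[
\fint_{\frac12Q}|u-m|^2=o(1)\lambda^2r^2 .
\]
We insert this in \eqref{e4.8} and use $\rho(m)\le C\theta$:
\[
\int_{\frac12J}|m'|\le C\frac r\theta\big(\theta\delta\lambda+o(1)\lambda^2r+\delta\lambda^2r\big)=o(1)\lambda r .
\]
So there are $m_0\in\D$ and a positive $\kappa=o(1)$ with $|m_0-u_Q|\le C\lambda r$ and $\fint_{\frac12Q}|u-m_0|^2\le\kappa^2\lambda^2r^2$.

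On the simplex we take $\bar u=m_0$, and then $L=1$. On the orthant we take $\bar u=m_0+\kappa\lambda r(1,0,\dots,0)$, and then $\bar\rho\ge c\kappa\theta$. In both cases
\[
\theta\le C(\bar\rho+\lambda r),\qquad L\le C|\log\kappa|\big(1+(|u-u_Q|/\theta)^{1/(2d)}\big).
\]
Let $W=|u-\bar u|/(\lambda r)$. Then $\fint_{\frac12Q}W^2\le C\kappa^2$, and \eqref{e4.5}, \eqref{e4.6} give $\fint_{\frac12Q}(1+W)^2L^4\le C|\log\kappa|^4$. We apply \eqref{e4.3} to $\frac12Q$. Since $\lambda rW\le\rho+\bar\rho$, we get
\[
\fint_{\frac14Q}G^2\le C\lambda^2\fint_{\frac12Q}W(1+W)L^2+C\delta\lambda^2\le C\lambda^2\big(\kappa|\log\kappa|^2+\delta\big).\qedhere
\]
\end{proof}

\subsection{Higher integrability}
The argument is of Gehring type, as in \cite{GS82}. Cylinders whose shape depends on the size of the solution were used for this purpose in \cite{GS19}, \cite{BDKS19} for porous medium equations. Here we generate them by successive subdivisions.

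A \emph{cell} is a set $S=U\times J$, where $U$ is a cube which meets $\Omega$. We choose $x\in U\cap\Omega$ and put $S^*=\Omega_r(x)\times8J$, with $r=8\operatorname{diam}U$. The numbers $r$, $\theta$ and $\rho_S:=\rho_{S^*}$ refer to the cylinder $S^*$. Given $\lambda$, and a constant $\Lambda\ge1$ to be fixed, we call $S$
\[
\text{\emph{good} if }\fint_{S^*}G^2\le\lambda^2,\qquad\text{\emph{balanced} if }\frac14\le\frac\theta{\rho_S+\Lambda\lambda r}\le4 .
\]

Let $S$ be good and balanced. Put $n=32$ and $\theta^\sharp=\rho_S+\Lambda\lambda r/n$, so that $\theta/(4n)\le\theta^\sharp\le4\theta$. We cut $U$ into $n^d$ equal cubes and $J$ into $l=\lceil n^2\theta^\sharp/\theta\rceil$ equal intervals. Since $8\le l\le4n^2$, each of the resulting \emph{children} $S'$ satisfies
\[
(S')^*\subset\tfrac14S^*,\qquad|(S')^*|\ge c|S^*|,\qquad r'=r/n,\qquad\theta^\sharp\le\theta'\le2\theta^\sharp .
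\]
By \eqref{e4.5} with $K=4$, we have $|\rho_{S'}-\rho_S|\le C_0\lambda r$, where $C_0\ge1$ does not depend on $\Lambda$. We fix $\Lambda=2nC_0$. Then $\rho_{S'}+\Lambda\lambda r'$ lies between $\theta^\sharp/2$ and $3\theta^\sharp/2$, so the children are balanced.

Fix $[t_1,t_2]\subset(0,T)$. For large $\lambda$ put
\[
I_\lambda=(t_1-\lambda^{-1},t_2+\lambda^{-1}),\qquad E_\lambda=(\Omega\times I_\lambda)\cap\{G>\lambda\},\qquad\Phi(\lambda)=\int_{E_\lambda}G^2 .
\]
We cover $\Omega\times I_\lambda$ by disjoint cells which meet it, with $r=r_\Omega$ and $\theta=\Lambda\lambda r_\Omega$. Their cylinders lie in $\Omega\times I_{\lambda/2}$. On them $\rho_S=O(1)$ and $\fint G^2=O(\lambda)$, so they are good and balanced when $\lambda$ is large. We subdivide repeatedly and stop at each cell which is not good. At almost every point outside the stopped cells we have $G\le\lambda$, by differentiation of the integral of $G\in L^2$. Stopped cells have good parents, and therefore
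\[
\Phi(\lambda)\le C\lambda^2\sum_{S'\text{ stopped}}|S'| .
\]

If $S$ is the parent of a stopped cell $S'$, then $\fint_{\frac14S^*}G^2>c\lambda^2$. Lemma \ref{l4.4}, with $K=4\Lambda$, gives a fixed $\delta$ such that $\fint_{S^*}G>\delta\lambda$ or $\fint_{S^*}\rho^2>\delta\lambda^2$. In the first case, by the Cauchy--Schwarz inequality, $E_{\delta\lambda/2}$ fills at least the fraction $\delta^2/4$ of $S^*$, so that $\M\mathbf 1_{E_{\delta\lambda/2}}\ge c$ on $S'$. In the second case $\M(\rho^2)\ge c\lambda^2$ on $S'$. The stopped cells are disjoint and $\rho^2\in L^{1+1/d}$. Hence
\[
\Phi(\lambda)\le C_1\lambda^2|E_{\delta\lambda/2}|+C_u\lambda^{-2/d},
\]
where only $C_u$ depends on $u$. Fix $b\ge1$ with $b^2\ge2C_1$. The sets $E_\lambda$ decrease, so $\Phi(b\lambda)\le\Phi(\lambda)$ and
\[
\lambda^2|E_{\delta\lambda/2}|\le4\delta^{-2}\big(\Phi(\delta\lambda/2)-\Phi(b\lambda)\big)+b^{-2}\Phi(b\lambda).
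\]
Collecting the terms in $\Phi(b\lambda)$, we find $\Phi(b\lambda)\le\vartheta\,\Phi(\delta\lambda/2)+2C_u\lambda^{-2/d}$ for large $\lambda$, with $\vartheta<1$ independent of $u$. By iteration, $\Phi(\lambda)=O(\lambda^{-\varepsilon})$ for some $\varepsilon>0$ independent of $u$. This proves \eqref{e2.8} whenever $2<2p<2+\varepsilon$.

\section{The Second Order Estimates}\label{s5}

We now deduce \eqref{e2.9} from \eqref{e2.8}, for any $p>1$. We freeze the coefficients at a single point and use a maximal function to control all scales around it. This scheme goes back to Calder\'on and Zygmund \cite{CZ61} and Caffarelli \cite{Caf89}. A direct estimate loses a logarithm, which we remove by a cancellation in the time variable.

\subsection{The frozen system}\label{ss5.1}
Let $\widetilde\Omega=(\Omega-x)/r_*$, where $x\in\overline\Omega$ and $r_*\le r_\Omega$, and let
$Z_r=(\widetilde\Omega\cap B_r(0))\times(-r^2,r^2)$. Let $\bar A$ be a constant matrix with $|\bar A|\le C$ and spectrum in $\{\operatorname{Re}\mu\ge c\}$. If $\tilde k$ is the Neumann heat kernel of $\widetilde\Omega$, the Neumann kernel of $\partial_s-\bar A\Delta$ is
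\[
\Gamma(s,y,y')=\frac1{2\pi i}\oint\tilde k(\mu s,y,y')(\mu-\bar A)^{-1}d\mu\qquad(s>0),
\]
with a fixed contour in the right half plane. We put $\Gamma=0$ for $s\le0$. By \eqref{e4.1} and scaling, for $|s|\le4$,
\begin{equation}\label{e5.1}
|\partial_s^j\nabla_y^l\nabla_{y'}^m\Gamma|\le C\big(|y-y'|+|s|^{1/2}\big)^{-d-2j-l-m},
\end{equation}
uniformly in $x$, $r_*$ and $\bar A$. The normal derivative of $\Gamma$ in $y'$ vanishes on $\partial\widetilde\Omega$.

Suppose that $v,\nabla v\in L^2(Z_1)$ and $F,\tilde f\in L^1(Z_1)$, and that
\begin{equation}\label{e5.2}
\partial_sv=\dv(\bar A\nabla v+F)+\tilde f
\end{equation}
weakly in $Z_1$, with no flux through $\partial\widetilde\Omega$. Let $\chi$ be a cut-off function for $Z_{1/2}$ in $Z_1$, and set
\[
\mathcal F=\chi F-\bar Av\otimes\nabla\chi,\qquad\varphi=\chi\tilde f+v\,\partial_s\chi-(\bar A\nabla v+F)\nabla\chi .
\]
Then $\chi v$ solves \eqref{e5.2} with the data $\mathcal F,\varphi$. Testing with smooth solutions of the adjoint problem, we obtain for almost every $(y,s)\in Z_{1/2}$
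\begin{equation}\label{e5.3}
v(y,s)=\iint\big(\Gamma(s-s',y,y')\varphi-\nabla_{y'}\Gamma(s-s',y,y')\cdot\mathcal F\big)\,dy'ds' .
\end{equation}
By \eqref{e5.1} and Fubini's theorem, the contribution $v_r$ of the data in $Z_r$ satisfies
\begin{equation}\label{e5.4}
\fint_{Z_r}|v_r|\le C\fint_{Z_r}\big(r|\mathcal F|+r^2|\varphi|\big).
\end{equation}

\subsection{The time derivative}
Let $I'\Subset I\Subset(0,T)$ be open intervals, with $G\in L^{2p}(\Omega\times I)$. Fix $2<q<2p$ and put
\[
G^*=\big(\M(G^q\mathbf 1_{\Omega\times I})\big)^{1/q}\in L^{2p}.
\]

\begin{prop}\label{p5.1}
Let $z=(x,t)$ and $z'=(x,t')$ be Lebesgue points of $u$ in $\Omega\times I'$, at which $G^*$ is finite. Then, with $\lambda_0=1/\operatorname{dist}(I',\partial I)$,
\begin{equation}\label{e5.5}
|u(z)-u(z')|\le C\big(G^*(z)+G^*(z')+\lambda_0\big)^2|t-t'| .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: rescaling.} Put $\lambda=G^*(z)+G^*(z')+\lambda_0$. By symmetry we may assume that $\theta:=\rho(z)\ge\rho(z')$. Note that $1\le\theta\le\lambda$. Let $r_*=\varepsilon_0\theta/\lambda$, where $\varepsilon_0\le r_\Omega$ is a small constant. If $|t-t'|\ge2^{-12}r_*^2/\theta$, then $|u(z)-u(z')|\le2\theta\le C\lambda^2|t-t'|$. We therefore assume that
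\[
\sigma=\theta(t'-t)/r_*^2\qquad\text{satisfies}\qquad0<R:=|\sigma|^{1/2}<2^{-6}.
\]

For $r\le r_*$, the cylinder $Q_r=\Omega_r(x)\times(t-r^2/\theta,t+r^2/\theta)$ lies in $\Omega\times I$. It satisfies \eqref{e4.4}, and $\fint_{Q_r}G^q\le C\lambda^q$. By \eqref{e4.5},
\[
|\rho_{Q_r}-\rho_{Q_{r/2}}|\le C\frac{\lambda r}\theta(\theta+\rho_{Q_r}).
\]
We fix $\varepsilon_0$ so that $C\varepsilon_0\le1/2$. Then $\theta+\rho_{Q_r}\le(1+2C\lambda r/\theta)(\theta+\rho_{Q_{r/2}})$. The product of these factors over the dyadic radii is bounded, and $\rho_{Q_r}\to\rho(z)$ as $r\to0$. Hence $\rho_{Q_r}\le C\theta$. Summing \eqref{e4.5} over the dyadic radii, we get
$(\fint_{Q_r}|u-u(z)|^q)^{1/q}\le C\lambda r$. Since $\rho(z')\le\theta$, the same argument applies at $z'$, with the same $\theta$.

The function
\[
v(y,s)=\theta^{-1}\big(u(x+r_*y,\,t+r_*^2s/\theta)-u(z)\big)
\]
solves \eqref{e5.2} with
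\[
\bar A=\frac{A(u(z))}\theta,\qquad F=B\nabla v,\qquad B=\frac{A(u)}\theta-\bar A,\qquad\tilde f=\frac{r_*^2f(u)}{\theta^2}.
\]
By \eqref{e3.1}, $\bar A$ is as in Section \ref{ss5.1}. By \eqref{e2.5}, $|B|\le C|v|$, $|\nabla B|\le C|\nabla v|$ and $|\tilde f|\le C(1+|v|)^2$. We have $v(0,0)=0$, and we must prove that $|v(0,\sigma)|\le CR^2$.

Let $Z_r'=Z_r+(0,\sigma)$. Comparing averages over $Z_R'\subset Z_{2R}$, we see that $|v(0,\sigma)|\le CR$. Thus
\begin{equation}\label{e5.6}
\fint_{Z_r}\Big(|\nabla v|^q+\Big|\frac vr\Big|^q\Big)\le C\quad(r\le1),\qquad
\fint_{Z_r'}\Big(|\nabla v|^q+\Big|\frac vR\Big|^q\Big)\le C\quad(r\le R),
\end{equation}
and consequently
\begin{equation}\label{e5.7}
\fint_{Z_r}\Big(\frac{|\mathcal F|}r+|\varphi|\Big)\le C\quad(r\le1),\qquad
\fint_{Z_r'}\Big(\frac{|\mathcal F|}R+|\varphi|\Big)\le C\quad(r\le R).
\end{equation}

Formula \eqref{e5.3} holds at the point $(0,0)$ itself. Indeed, by \eqref{e5.1}, \eqref{e5.4} and \eqref{e5.7}, the data in $Z_{2r}$ contribute $O(r)$ both to the integral at this point and to its mean over $Z_r$. The contribution of the other data oscillates by $O(r|\log r|)$ on $Z_r$. We let $r\to0$ and use the Lebesgue property. The same argument applies at $(0,\sigma)$.

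\emph{Step 2: the oscillation in time.} We write $v_i=v(y,s_i)$, and similarly for other functions. For $r\le1/4$ and $a\ge1$, put
\[
\omega_a(r)=\Big(\fint_{Z_r}\fint_{-r^2}^{r^2}|v_1-v_2|^a\,ds_2\,dy\,ds_1\Big)^{1/a}.
\]
By \eqref{e5.4} and \eqref{e5.7}, the data in $Z_{2r}$ contribute at most $Cr^2$ to $\omega_1(r)$. By \eqref{e5.1} and \eqref{e5.7}, the data in each shell $Z_{2^{j+1}r}\setminus Z_{2^jr}$, $j\ge1$, produce a function whose time derivative is bounded by $C$ on $Z_r$. Hence $\omega_1(r)\le Cr^2|\log r|$. Also $\omega_q(r)\le Cr$ by \eqref{e5.6}. As $q>2$, interpolation gives $\alpha>0$ such that
\begin{equation}\label{e5.8}
\omega_2(r)\le Cr^{1+\alpha}.
\end{equation}

\emph{Step 3: the cancellation.} Let $\Xi(y,s)=-\int_0^\sigma\Gamma(a-s,0,y)\,da$. For $y\ne0$ we have $\partial_s\Xi=\Gamma(\sigma-s,0,y)-\Gamma(-s,0,y)$. Therefore
\[
v(0,\sigma)=\iint(\partial_s\Xi\,\varphi-\partial_s\nabla\Xi\cdot\mathcal F).
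\]
Outside $Z_{2R}$, \eqref{e5.1} gives $|\partial_s^j\nabla^m\Xi|\le CR^2(|y|+|s|^{1/2})^{-d-2j-m}$.

Put $r_j=2^{j+3}R$, and choose $j_*$ with $1/8<r_{j_*-1}\le1/4$. Take a parabolic dyadic partition of unity $\psi_0,\dots,\psi_{j_*}$ as follows. The function $\psi_0$ equals $1$ on $Z_{4R}$ and is supported in $Z_{8R}$. For $0<j<j_*$, $\psi_j$ is supported in $Z_{r_j}\setminus Z_{r_j/4}$. The function $\psi_{j_*}$ vanishes on $Z_{1/16}$. Then $v(0,\sigma)=\sum_jY_j$, where
\[
Y_j=\iint(n_j\varphi-N_j\cdot\mathcal F),\qquad n_j=\partial_s(\psi_j\Xi),\qquad N_j=\partial_s(\psi_j\nabla\Xi).
\]
For $j\ge1$ we have
\begin{equation}\label{e5.9}
|n_j|+r_j|N_j|+r_j^2|\dv N_j|\le CR^2r_j^{-d-2}.
\end{equation}
Hence $|Y_{j_*}|\le CR^2$. The terms of $Y_0$ which contain $\partial_s\psi_0$ are bounded by $CR^2$ in the same way. In its other terms we estimate the two kernels $\Gamma$ separately, on dyadic shells around $(0,0)$ and $(0,\sigma)$. By \eqref{e5.7}, a shell of radius $r\le CR$ contributes at most $CrR$. Thus $|Y_0|\le CR^2$.

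Now let $0<j<j_*$. On $Z_{r_j}$ we have $\mathcal F=F$ and $\varphi=\tilde f$. For each $y$, the kernels $n_j$ and $N_j$ have zero integral in $s$. We may therefore replace $F$ and $\tilde f$ in $Y_j$ by $F_1-F_2$ and $\tilde f_1-\tilde f_2$, where $s_1=s$, and average over $|s_2|<r_j^2$. We use the identity
\[
F_1-F_2=(B_1-B_2)\nabla v_1-(\nabla B_2)(v_1-v_2)+\nabla\big(B_2(v_1-v_2)\big)
\]
and the bounds
\[
|B_1-B_2|\le C|v_1-v_2|,\qquad|\tilde f_1-\tilde f_2|\le C(1+|v_1|+|v_2|)|v_1-v_2| .
\]
The last term of the identity is integrated by parts in $y$. No boundary term appears, because $N_j\cdot\nu=0$ on $\partial\widetilde\Omega$. The Cauchy--Schwarz inequality, with \eqref{e5.6}, \eqref{e5.8} and \eqref{e5.9}, gives
\[
|Y_j|\le CR^2r_j^{-1}\omega_2(r_j)\le CR^2r_j^\alpha .
\]
The sum over $j$ is at most $CR^2$. In the original variables this is \eqref{e5.5}.
\end{proof}

By \eqref{e5.5}, the difference quotients of $u$ in time are bounded in $L^p$, locally in $I'$. Since $p>1$, it follows that $\partial_tu\in L^p_{loc}(0,T;L^p(\Omega))$.

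\subsection{The space derivatives}
By \eqref{e2.5} and \eqref{e3.1}, $|A^{-1}|\le C/\rho$. For a unit vector $e\in\E$, the function $\Psi=(A^{-1})^{\mathsf T}e$ therefore satisfies the hypothesis of Lemma \ref{l4.1}. We test the equation with $\phi_\delta$ and let $\delta\to0$. As $\Psi(u)\cdot A(u)\nabla u=\nabla(e\cdot u)$, we obtain
\[
\iint\nabla(e\cdot u)\cdot\nabla\zeta=\iint\zeta\,\big[(f-\partial_tu)\cdot\Psi(u)-A(u)\nabla u:\nabla\Psi(u)\big].
\]
The bracket is bounded by $C(|\partial_tu|+G^2)$, which belongs to $L^p$. So, for almost every $t$, the function $e\cdot u$ is a weak solution of a Neumann problem for the Laplacian with right-hand side in $L^p(\Omega)$. The elliptic $W^{2,p}$ estimate gives $u\in L^p_{loc}(0,T;W^{2,p}(\Omega))$ and $\partial_\nu u=0$. Moreover, almost everywhere,
\[
\partial_tu=A(u)\Delta u+\sum_{k=1}^d\big(DA(u)\partial_ku\big)\partial_ku+f(u).
\]
Theorem \ref{t2.1} is proved.

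\section{The Singular Set}\label{s6}

We finally prove Theorem \ref{t2.2}. We use a Campanato iteration, as in \cite{GS82} and \cite{BRZ22}, on cylinders adapted to the local density. For $z=(x,t)\in\overline\Omega\times(0,T)$, $\theta\ge1$ and $r\le r_\Omega$ with $r^2<\min(t,T-t)$, put
\[
Q_r=\Omega_r(x)\times\Big(t-\frac{r^2}\theta,t+\frac{r^2}\theta\Big),\qquad\lambda_r^2=\fint_{Q_r}G^2,\qquad\mu_r=\frac{\lambda_rr}\theta .
\]

\begin{lem}\label{l6.1}
There are $\beta\in(0,1/8)$ and $\mu_0>0$ such that $\theta/2\le\rho_{Q_r}\le2\theta$ and $\mu_r\le\mu_0$ imply $\mu_{\beta r}\le\beta^{1/2}\mu_r$.
\end{lem}

\begin{proof}
Write $\lambda=\lambda_r$ and $\mu=\mu_r$. Here $C$ does not depend on $\beta$, and $o(1)$ refers to $\mu\to0$ with $\beta$ fixed. All of Lemma \ref{l4.3} applies to $Q_r$. We regard $w=(u-u_{Q_r})/(\lambda r)$ as a function on $Z_1$, by rescaling. Then $w$ and $\nabla w$ are bounded in $L^2(Z_1)$, and $w$ solves \eqref{e5.2} with
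\[
\bar A=A(u_{Q_r})/\theta,\qquad|F|\le C\mu|w||\nabla w|,\qquad|\tilde f|\le C\mu\rho^2/\lambda^2 .
\]
By \eqref{e5.3}, $w=w_0+w_1$ on $Z_{1/4}$, where $w_0$ comes from the data outside $Z_{1/2}$. This function and its first derivatives are bounded by $C$. By \eqref{e5.4}, $\|w_1\|_{L^1}\le C\mu$, and then $\|w_1\|_{L^2}=o(1)$ by \eqref{e4.7}. If $\bar w$ is the mean of $w$ over $Z_{2\beta}$, it follows that
\[
|\bar w|\le C+o(1),\qquad\fint_{Z_{2\beta}}|w-\bar w|^2\le C\beta^2+o(1).
\]

We apply \eqref{e4.3} to $Q_{2\beta r}$, with $\bar u=u_{Q_{2\beta r}}$. For small $\mu$ we have $\bar\rho\ge\theta/4$ and $\fint_{Q_{2\beta r}}\rho^2\le C\theta^2\le C\lambda^2$. Where $\mu|w|\le1$, we have $L\le C$. Elsewhere $|w|\le2|w_1|$, so that
\[
|w-\bar w|^2L^2\le C|w_1|\,|w|\,(\mu|w|)^{1/d}.
\]
The integral of the right-hand side is $o(1)$ by \eqref{e4.6}. Therefore $\lambda_{\beta r}^2\le(C_2+o(1))\lambda^2$, with $C_2$ independent of $\beta$. We choose $\beta$ with $2C_2\beta\le1$, and then $\mu_0$ small.
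\end{proof}

Suppose that, for some $r$ and $\theta$,
\begin{equation}\label{e6.1}
|\rho_{Q_r}-\theta|<\theta/4,\qquad\mu_r<\mu_1 .
\end{equation}
As long as Lemma \ref{l6.1} applies at the radius $s$, \eqref{e4.5} gives $|\rho_{Q_{\beta s}}-\rho_{Q_s}|\le C\mu_s\theta$. If the constant $\mu_1$ is small enough, an induction shows that the lemma applies at all the radii $\beta^jr$. Hence
\[
\fint_{Q_s}|u-u_{Q_s}|^2\le C\theta^2s/r\qquad(0<s\le r).
\]
Conditions \eqref{e6.1} remain true when $z$ is moved slightly in $\overline\Omega\times(0,T)$. By Campanato's criterion, $u$ is H\"older continuous near $z$.

Let $\Sigma$ be the relatively closed set of points where \eqref{e6.1} fails for all $r$ and $\theta$. Let $z\in\Sigma$ and let $r$ be small. The mean $\rho_{Q_r}$ depends continuously on $\theta\ge1$ and is at least $1$. It is bounded because $u\in L^\infty(0,T;L^1(\Omega))$. So $\rho_{Q_r}=\theta$ for some $\theta\ge1$, and for this value $\mu_r\ge\mu_1$. With $\widehat Q_r=\Omega_r(x)\times(t-r^2,t+r^2)\supset Q_r$, we obtain
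\[
\mu_1^2\le Cr^{-d}\int_{\widehat Q_r}G^2\le C\Big(r^{2p-d-2}\int_{\widehat Q_r}G^{2p}\Big)^{1/p}.
\]
Thus $\Sigma$ contains no Lebesgue point of $G^{2p}$ for standard parabolic cylinders, and it has Lebesgue measure zero. By Vitali's covering lemma, the $(d+2-2p)$-dimensional parabolic measure of a compact part of $\Sigma$ is at most $C\int_{\mathcal O}G^{2p}$, for every neighborhood $\mathcal O$ of that part. By \eqref{e2.8} this integral can be made arbitrarily small. Theorem \ref{t2.2} is proved.

\end{document}
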